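\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Cov}{\mathrm{Cov}_0}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{The Quadratic Price of Efficient Communication\\
\large Via Hidden Colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

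\begin{document}
\maketitle

\begin{abstract}
We show that efficiently designed protocols can be nearly quadratically longer than optimal ones, even when observations are independent and uniform and exactly one of two actions is correct. Such a game is a total Boolean $n\times n$ matrix $F$, and the cost of playing it perfectly is its deterministic communication complexity $CC(F)$. For every $\epsilon>0$:
\begin{itemize}
\item Unless NP has quasi-polynomial time algorithms, no polynomial-time algorithm distinguishes $CC(F)\le k$ from $CC(F)\ge k^{2-\epsilon}$.
\item Unless NP has randomized quasi-polynomial time algorithms, no polynomial-time algorithm distinguishes $CC(F)\le(\log n)^{1/2+\epsilon}$ from $CC(F)\ge(1-o(1))\log n$, the cost of revealing an entire observation.
\end{itemize}
Yao asked in 1979 how hard it is to compute $CC(F)$. The problem was recently proved NP-hard, but the published reductions exclude only additive approximations. Our exponent $2$ is optimal unless some matrices separate communication complexity from the logarithm of the rank by a power larger than $2$, and no such matrices are known.

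The main construction turns any graph into a total matrix. A coloring of the graph lets the agents run a cheap elimination tournament. If the graph has no large independent set, then even certifying the answer is expensive. We apply the construction to graphs obtained from a linearity test, which we analyze by lowering the degree of a Gowers norm.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Suppose that two cooperating agents could always reach the right decision after a short conversation. Can they work out what to say? If they have only polynomial time to plan, how much longer must they talk?

Bedaywi, Emmons, Haghtalab, and Russell \cite{BEHR} study these questions in games of common interest. They show that when $k$ bits achieve some utility, an efficient algorithm comes within $\delta$ of that utility using $2^{O(k)}/\delta^2$ bits. They also show that perfect play forces an exponential blowup unless $\mathrm P=\mathrm{NP}$. Their hard games have strongly correlated observations, so that most observation pairs never occur.

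They single out the remaining basic case, in which observations are independent and each pair has one correct action, and they expect hardness there to be very difficult to prove. The obstacle is that such a game is a fully specified matrix. Its rank is easy to compute, and the log-rank conjecture \cite{LS} predicts that the logarithm of the rank determines the communication complexity up to a polynomial. Any reduction must therefore hide the complexity of a matrix from linear algebra.

This case is also the original form of the problem, posed by Yao \cite{Yao} when he introduced communication complexity. Exact computation was proved NP-hard only in 2025 \cite{HIL25,GHM}. Those results leave open whether an efficient designer could always come within one percent of the optimum. We ask:
\begin{quote}
\emph{For a \textbf{total} Boolean function, how far from \textbf{optimal} must an \textbf{efficiently} designed protocol be?}
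\end{quote}

The largest known gap between communication complexity and the logarithm of the rank is quadratic \cite{GPW,Pab}. We show that essentially all of this gap can be turned into computational hardness.

\subsection{Model and Results}

A matrix $F:X\times Y\to\{0,1\}$ defines a communication game in the sense of \cite{BEHR}. Alice and Bob observe independent uniform elements $x\in X$ and $y\in Y$ and exchange bits. Charlie reads the transcript and earns reward $1$ for all three agents if he plays $F(x,y)$. We write $CC(F)$ for the least length of a policy that always earns the reward, and $n$ for the number of observations per agent. Algorithms receive the whole matrix. Let $\mathrm{QP}$ and $\mathrm{BPQP}$ denote deterministic and bounded-error randomized quasi-polynomial time.

\begin{theorem}[Theorem~\ref{thm:main} Informally]\label{thm:intro-main}
Let $\epsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{QP}$, no polynomial-time algorithm, given a total Boolean matrix $F$ and an integer $k$, distinguishes
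\[
CC(F)\le k\qquad\text{from}\qquad CC(F)\ge k^{2-\epsilon}.
\]
Likewise, no polynomial-time algorithm always outputs a perfect policy of length $O(CC(F)^{2-\epsilon})$.
\end{theorem}

The agents can always play perfectly with $\lceil\log n\rceil+1$ bits: Alice reveals her observation and Bob announces the action. The hard games can be made so small that this policy is essentially optimal on the expensive side of the gap.

\begin{theorem}[Theorem~\ref{thm:small} Informally]\label{thm:intro-small}
Let $\epsilon\in(0,1/2)$. Unless $\mathrm{NP}\subseteq\mathrm{BPQP}$, no polynomial-time algorithm distinguishes
\[
CC(F)\le(\log n)^{1/2+\epsilon}\qquad\text{from}\qquad CC(F)\ge\log n-(\log n)^{1/2+\epsilon}.
\]
Consequently, $CC(F)$ cannot be approximated within $(\log n)^{\beta}$ for any fixed $\beta<1/2$.
\end{theorem}

\begin{remark}
If the log-rank conjecture holds with exponent $2+o(1)$, then the exponents $2$ and $1/2$ in these gap problems are optimal (Proposition~\ref{prop:barrier}). So improving either exponent requires a larger log-rank separation than any now known. We do not prove optimality unconditionally.
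\end{remark}

\paragraph{Comparison to Earlier Hardness Results}
Kushilevitz and Weinreb \cite{KW} excluded some constant approximation ratio under cryptographic assumptions such as the hardness of factoring. They excluded larger ratios under stronger hypotheses. Hirahara, Ilango, and Loff \cite{HIL25} and Gaspers, He, and Mackenzie \cite{GHM} independently proved exact NP-hardness. The current version of \cite{GHM} extends this to every constant additive error, and to additive error $\Omega(\log n/\log\log n)$ under the randomized Exponential Time Hypothesis. It explicitly leaves open every fixed multiplicative ratio above one. Our theorems give a ratio that is polynomial in the optimum, under a standard worst-case assumption.

Our lower bound holds even for the number of rectangles needed to cover the zeros of $F$. It therefore also applies to the partition number, the parameter that governs the guarantees of \cite{BEHR}: partition number $r$ is hard to distinguish from $r^{(\log r)^{1-\epsilon}}$.

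\paragraph{A Transfer Theorem from Graphs to Games}
The central tool applies to every graph and uses no complexity assumption. Write $\chi(\Gamma)$ for the chromatic number of $\Gamma$, and $\iota(\Gamma)$ for the largest fraction of its vertices in an independent set.

\begin{theorem}[Theorem~\ref{thm:transfer} Informally]\label{thm:intro-transfer}
From a graph $\Gamma$ with at most $2^\ell$ vertices and an integer $2\le m\le\ell$, one can construct a total Boolean matrix $F$ in time $2^{\mathrm{poly}(\ell)}$ such that
\[
\frac m2\Big(\log\frac1{\iota(\Gamma)}-O(\log\log\ell)\Big)\ \le\ CC(F)\ \le\ O\big((m\log\chi(\Gamma)+\ell)\log^2\ell\big).
\]
\end{theorem}

\subsection{Techniques and Proof Overview}

\paragraph{The Cost of Checking a Promise.}
Hardness for correlated observations comes from the following task \cite{ILO,BEHR}. Alice and Bob hold vertices of $\Gamma$ that are promised to be equal or adjacent, and they must decide which. Comparing colors solves the task with about $\log\chi(\Gamma)$ bits. The obvious way to make the task total is to require the agents to check the promise. That check can cost $\ell$ bits, which erases the advantage of the coloring. We will create $m$ copies of the task in such a way that the promise has to be checked only once.

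\paragraph{Candidates and Races.}
Our game has $m$ candidates, and its value is $1$ if one of them is \emph{valid}. Each pair of candidates runs a race along a list of positions, and the first position that is not a tie decides the race. A valid candidate must win all of its races within a total budget of about $\ell$ positions. At most one candidate can do so. Certifying that a candidate exceeds its budget takes about $\ell$ bits, and each race concerns only two candidates. Ruling out everyone in this way thus takes about $m\ell$ bits. This mechanism is modeled on Pabbaraju's optimal unambiguous DNFs \cite{Pab}, which settle conflicts by the earliest hash value.

\paragraph{Pointers That Only a Coloring Can Find.}
Suppose that each candidate also carried pointers to the positions at which it claims to win. The agents could then eliminate one of any two candidates by inspecting a single position. But the game would always be easy. We therefore give each candidate many cells that might hold its pointers, as in the cheat sheet method \cite{ABK,ABB}. The address of the relevant cell is the answer to a few equal-or-adjacent questions.

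With a coloring, the agents guess all $m$ addresses, eliminate all candidates but one, and check the survivor in full. A wrong guess is harmless, because it occurs only for a candidate whose promise fails, and such a candidate is invalid. If instead $\Gamma$ has no large independent set, then few bits cannot narrow down the address of a candidate, and the pointers give no shortcut.

\paragraph{The Coloring Gap We Need.}
For a quadratic gap in Theorem~\ref{thm:intro-transfer}, it must be hard to distinguish $\log\chi\le\ell^{\epsilon}$ from $\log(1/\iota)\ge\ell^{1-\epsilon}$. A gap of the strength given by Khot and Ponnuswami \cite{KP}, with $\log\chi$ around $\ell^{3/4}$, would yield only the exponent $5/4$. We therefore derive the required gap directly from the PCP theorem and parallel repetition.

We use a hypergraph linearity test \cite{ST}, in which $O(t^{1/d})$ bits determine the honest answers to $t$ queries. Its error is controlled by a $U^d$ Gowers norm, which we must bound by $2^{-\Omega(t)}$. We do not use an inverse theorem. We show that a large $U^r$ norm gives either a large $U^{r-1}$ norm or a good strategy in a repeated two-prover game. For unsatisfiable formulas the second alternative is impossible. The induction ends at $U^1$, where the norm is zero. This follows the degree-lowering philosophy of Peluse and Prendiville \cite{PP}.

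\section{Preliminaries}

\subsection{Notation}

Logarithms are in base two, and $[m]=\{1,\dots,m\}$. Random elements of finite sets are uniform unless stated otherwise. The \emph{density} $\dens(I)$ of a subset is the fraction of the ambient set that it occupies. We use Shearer's lemma in the following form.

\begin{lemma}[Projection Inequality \cite{CGFS}]\label{lem:shearer}
Let $I$ be a subset of a finite product of finite sets, and let $I_1,\dots,I_m$ be its projections onto $m$ sets of coordinates. If each coordinate belongs to at most two of these sets, then $\dens(I)^2\le\prod_i\dens(I_i)$.
\end{lemma}

\subsection{Communication Complexity}

A \emph{policy} is a deterministic protocol tree with an action at each leaf. Its length is its height. The inputs reaching a leaf form a rectangle. Let $N(F)$ be the least number of monochromatic rectangles that partition $F$, and let $\Cov(F)$ be the least number of all-zero rectangles that cover its zeros. Then \cite{KN}
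\begin{equation}\label{eq:basic}
\Cov(F)\le N(F)\le2^{CC(F)}\qquad\text{and}\qquad\rank(F)\le2^{CC(F)}.
\end{equation}

\begin{definition}[Zero Sets]
A \emph{zero set} of $F:X\times X\to\{0,1\}$ is a set $I\subseteq X$ such that $F$ vanishes on $I\times I$.
\end{definition}

\begin{proposition}[Covering the Diagonal]\label{prop:diag}
If $F$ vanishes on its diagonal and every zero set has density at most $2^{-K}$, then $CC(F)\ge\log\Cov(F)\ge K$.
\end{proposition}
\begin{proof}
An all-zero rectangle $A\times B$ covers the diagonal entries indexed by $A\cap B$, which is a zero set.
\end{proof}

\subsection{Gowers Norms}

Let $H$ be a finite vector space over $\F_2$ and let $f:H\to\mathbb R$. For a linear map $\sigma:H\to\F_2$, put $\hat f(\sigma)=\E_xf(x)(-1)^{\sigma(x)}$. For $h\in H^r$ and $\omega\in\{0,1\}^r$, put $\omega\cdot h=\sum_j\omega_jh_j$. The Gowers norm is defined by
\[
\norm f_{U^r}^{2^r}=\E_{x\in H,\,h\in H^r}\prod_{\omega\in\{0,1\}^r}f(x+\omega\cdot h).
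\]
In particular $\norm f_{U^1}=|\E f|$. We need three standard facts; see \cite{Gow,BNS} and \cite[Chapter 11]{TV}.

\begin{lemma}[Basic Properties of Gowers Norms]\label{lem:gowers}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $r\ge2$, and for $h\in H^{r-2}$ let $g_h(x)=\prod_{\omega\in\{0,1\}^{r-2}}f(x+\omega\cdot h)$. Then $\norm f_{U^r}^{2^r}=\E_h\sum_\sigma\hat g_h(\sigma)^4$.
\item For functions $(f_\omega)_{\omega\in\{0,1\}^r}$, we have $|\E_{x,h}\prod_\omega f_\omega(x+\omega\cdot h)|\le\prod_\omega\norm{f_\omega}_{U^r}$.
\item Let $b_1,\dots,b_r:H^r\to[-1,1]$, where $b_j$ does not depend on its $j$th argument. Then $|\E_hf(h_1+\dots+h_r)\prod_jb_j(h)|\le\norm f_{U^r}$.
\end{enumerate}
\end{lemma}

\subsection{Two-Prover Games}

In a two-prover game, a referee samples a pair of questions and sends one to each prover. Whether the provers win depends on the two questions and their two answers. They may share randomness but may not communicate. The \emph{value} is their best winning probability. The $t$-fold repetition requires them to win $t$ independent copies at once.

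\begin{theorem}[Parallel Repetition \cite{Raz,Hol}]\label{thm:pr}
There is an absolute constant $c_0>0$ with the following property. If a game has value at most $1-\eta$ and at most $M\ge2$ possible pairs of answers, then its $t$-fold repetition has value at most $\exp(-c_0\eta^3t/\log M)$.
\end{theorem}

A \emph{label cover} instance has left vertices, right vertices, and a list of constraints $(v,v',\pi)$ with $\pi:A\to A'$. A labeling gives each left vertex a label in $A$ and each right vertex a label in $A'$. It satisfies $(v,v',\pi)$ if $\pi$ maps the label of $v$ to the label of $v'$.

\begin{theorem}[Hardness of Label Cover \cite{AS,ALMSS,Raz}]\label{thm:lc}
Given a 3CNF formula $\varphi$ and $\eta\in(0,1/2)$, one can construct in time $|\varphi|^{O(\log(1/\eta))}$ a label cover instance with $|A|,|A'|\le\eta^{-O(1)}$ as follows. If $\varphi$ is satisfiable, some labeling satisfies every constraint. Otherwise, every labeling satisfies at most an $\eta$ fraction.
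\end{theorem}

In all reductions below, $|\varphi|$ is assumed to be sufficiently large in terms of the fixed constants.

\section{Coloring Gaps and How to Construct Them}\label{sec:coloring}

This section constructs the graphs that we later turn into games. Only the following statement is used outside it.

\begin{theorem}[Few Colors or No Large Independent Set]\label{thm:coloring}
For every integer $d\ge2$, a deterministic quasi-polynomial time algorithm maps a 3CNF formula $\varphi$ to a simple graph $\Gamma$ and an integer $t$, where $\log|\varphi|\le t\le(\log|\varphi|)^{O(d)}$ and $\log|V(\Gamma)|=O_d(t^{1+1/d})$, such that:
\begin{enumerate}[label=(\alph*)]
\item if $\varphi$ is satisfiable, then $\log\chi(\Gamma)=O_d(t^{1/d})$;
\item if $\varphi$ is unsatisfiable, then $\iota(\Gamma)\le2^{-\Omega_d(t)}$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:linear} converts $\varphi$ into linear equations. Section~\ref{sec:lowering} proves the Gowers norm estimate, and Section~\ref{sec:graph} builds the graph.

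\subsection{Linear Systems with Evenly Spread Errors}\label{sec:linear}

\begin{definition}[Linear Systems]
A \emph{linear system} has a finite set $\mathcal V$ of variables, a distinguished variable $o\in\mathcal V$, and a list $\mathcal E$ of \emph{equations}. An equation is an element of the space $\LL=\F_2^{\mathcal V}$ of formal sums of variables. The \emph{arity} is the largest number of variables in an equation.

An \emph{assignment} is a linear map $\sigma:\LL\to\F_2$ with $\sigma(o)=1$. It \emph{violates} $e$ if $\sigma(e)=1$. The system is \emph{$\gamma$-sound} if every assignment violates at least a $\gamma$ fraction of $\mathcal E$.
\end{definition}

The variable $o$ stands for the constant $1$. To color every vertex of our graph, we need each individual equation to be satisfied by most honest assignments. Randomizing the witness for this purpose is an idea of Feige and Kilian \cite{FK}. We combine it with H{\aa}stad's test \cite{Has} and with tensoring as in \cite{ABSS}.

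\begin{lemma}[A Hard Linear System]\label{lem:linear}
There is an absolute integer $C_0\ge1$ with the following property. Fix an integer $c\ge1$. Given $\varphi$, put $R=\lceil\log|\varphi|\rceil$. In quasi-polynomial time one can construct a linear system of arity at most $4^c$, with at most $2^{cR^{C_0}}$ variables and equations, such that:
\begin{enumerate}[label=(\alph*)]
\item if $\varphi$ is satisfiable, some distribution over assignments violates each equation with probability at most $R^{-c}$;
\item if $\varphi$ is unsatisfiable, the system is $4^{-c}$-sound.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $c=1$. Apply Theorem~\ref{thm:lc} with $\eta=1/(2R)$. Besides $o$, introduce variables $X_{v,\alpha}$ for left vertices $v$ and $\alpha\in\F_2^{A\times[R]}$, and variables $Y_{v',\beta}$ for right vertices $v'$ and $\beta\in\F_2^{A'}$.

Sample a constraint $(v,v',\pi)$, vectors $\alpha$ and $\beta$, and a bit $b$. Sample also $\nu\in\F_2^{A\times[R]}$: independently for each $a\in A$, put a random bit at a random position of row $a$, and zeros elsewhere. Write $\beta^\pi(a,j)=\beta(\pi(a))$. For every outcome of these choices, list the equation
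\[
e=X_{v,\alpha}+X_{v,\alpha+\beta^\pi+\nu}+Y_{v',\beta+b\mathbf 1}+b\,o .
\]
The system has size $2^{R^{O(1)}}$, which determines $C_0$.

Given a perfect labeling $(a_v),(a'_{v'})$, choose one random $j\in[R]$ and assign $X_{v,\alpha}\mapsto\alpha(a_v,j)$ and $Y_{v',\beta}\mapsto\beta(a'_{v'})$. The equation $e$ evaluates to $\nu(a_v,j)$, which is nonzero for at most one $j$. This proves (a).

For (b), suppose that $\sigma$ violates less than a quarter of the equations. Put $\phi_v(\alpha)=(-1)^{\sigma(X_{v,\alpha})}$ and $\psi_{v'}(\beta)=(-1)^{\sigma(Y_{v',\beta})}$, and index Fourier coefficients by sets. For $T\subseteq A\times[R]$, let $T_a$ be its part in row $a$. Let $\pi_2(T)$ be the set of $a'\in A'$ for which an odd number of pairs $(a,j)\in T$ have $\pi(a)=a'$. Fourier expansion gives
\[
\frac12<\E_e(-1)^{\sigma(e)}=\E_{(v,v',\pi)}\sum_{|T|\text{ odd}}\hat\phi_v(T)^2\,\hat\psi_{v'}(\pi_2(T))\prod_{a\in A}\Big(1-\frac{|T_a|}R\Big).
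\]
The square of the last product is at most $\exp(-2|T|/R)\le R/(2|T|)$. By Cauchy--Schwarz and Parseval,
\[
\frac1{2R}<\E_{(v,v',\pi)}\sum_{|T|\text{ odd}}\frac{\hat\phi_v(T)^2\,\hat\psi_{v'}(\pi_2(T))^2}{|T|}.
\]
Let $v$ sample $T$ with probability $\hat\phi_v(T)^2$ and use the row of a random element of $T$ as its label. Let $v'$ sample $S$ with probability $\hat\psi_{v'}(S)^2$ and use a random element of $S$. Empty sets give arbitrary labels. If $|T|$ is odd and $S=\pi_2(T)$, then $S$ is nonempty and the constraint holds with probability at least $1/|T|$. So some labeling satisfies more than an $\eta$ fraction of the constraints, and $\varphi$ is satisfiable.

For general $c$, use the variables $\mathcal V^c$, the distinguished variable $o^{\otimes c}$, and all equations $e_1\otimes\dots\otimes e_c$ with $e_i\in\mathcal E$. The tensor product of $c$ independent honest assignments proves (a). For (b), let $\sigma$ be any assignment of the new system. Whenever $\sigma(e_1\otimes\dots\otimes e_{i-1}\otimes o^{\otimes(c-i+1)})=1$, the map
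\[
w\mapsto\sigma(e_1\otimes\dots\otimes e_{i-1}\otimes w\otimes o^{\otimes(c-i)})
\]
is an assignment of the original system. It equals $1$ on at least a quarter of the choices $w=e_i$. Induction on $i$ gives soundness $4^{-c}$.
\end{proof}

\subsection{Lowering the Degree of a Gowers Norm}\label{sec:lowering}

Fix $d\ge2$ and a linear system of arity at most $a$. Put
\[
\VV=\LL^{\otimes(d-1)},\qquad\bo=o^{\otimes(d-1)},\qquad Q=2^{(a+1)^d}.
\]
For $0\le l\le d-1$, we regard $\LL^{\otimes l}$ as a subspace of $\VV$ by appending copies of $o$. For an equation $e$, let $S_e\subseteq\LL$ be the span of $o$ and the variables of $e$.

\begin{definition}[Views]
A \emph{view of level $l$}, where $0\le l\le d-1$, is a sequence $u=(e_1,\dots,e_l)$ of entries of $\mathcal E$. It defines subspaces $E_u\subseteq S_u\subseteq\VV$ by
\[
S_u=S_{e_1}\otimes\dots\otimes S_{e_l},\qquad
E_u=\sum_{j=1}^lS_{e_1}\otimes\dots\otimes S_{e_{j-1}}\otimes\{0,e_j\}\otimes S_{e_{j+1}}\otimes\dots\otimes S_{e_l}.
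\]
At level zero, $S_u=\{0,\bo\}$ and $E_u=\{0\}$. A \emph{label} of $u$ is a linear map $S_u\to\F_2$ that vanishes on $E_u$. For $1\le r\le d$, the distribution $\mathcal D_r$ picks a uniform level in $\{0,\dots,r-1\}$ and then a uniform view of that level.
\end{definition}

We always have $\bo\in S_u$ and $|S_u|\le Q$. Extending a view by one equation gives $S_u\subseteq S_{(u,e)}$. A label need not equal $1$ at $\bo$; in particular, zero is a label.

Call the $t$ coordinates of $\VV^t$ \emph{blocks}. A function $f:\VV^t\to[-1,1]$ is \emph{odd} if adding $\bo$ to any one block negates its value. For a tuple of views $\bu=(u_1,\dots,u_t)$, put $S_\bu=\prod_iS_{u_i}$ and $E_\bu=\prod_iE_{u_i}$. Define $f_\bu:S_\bu\to[-1,1]$ by
\[
f_\bu(x)=\E_{\nu\in E_\bu}f(x+\nu).
\]
Finally, let
\[
\Lambda_r(t)=\max_{f\text{ odd}}\ \E_{\bu\sim\mathcal D_r^t}\norm{f_\bu}_{U^r}^{2^r},\qquad\Lambda_r(0)=1.
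\]

\begin{theorem}[Odd Functions Are Exponentially Uniform]\label{thm:lowering}
Suppose the system is $\gamma$-sound, where $\gamma>0$. For each $1\le r\le d$ there are $M\ge1$ and $\lambda\in(0,1)$, depending only on $a,\gamma,d$, such that $\Lambda_r(t)\le M\lambda^t$ for all $t\ge0$.
\end{theorem}
\begin{proof}
We use induction on $r$. For $t\ge1$, oddness gives $\E f_\bu=0$, so $\Lambda_1(t)=0$.

Let $r\ge2$, assume $\Lambda_{r-1}(t)\le M\lambda^t$ for all $t$, and fix an odd $f$. Sample $\bu\sim\mathcal D_r^t$ and $h\in S_\bu^{r-2}$, and put
\[
g_{\bu,h}(x)=\prod_{\omega\in\{0,1\}^{r-2}}f_\bu(x+\omega\cdot h).
\]
By Lemma~\ref{lem:gowers}(a), we must bound $\E_{\bu,h}\sum_\sigma\hat g_{\bu,h}(\sigma)^4$. Write $\sigma(x)=\sum_i\sigma_i(x_i)$. Since $g_{\bu,h}$ is invariant under $E_\bu$, only those $\sigma$ contribute for which every $\sigma_i$ is a label of $u_i$.

Call a view \emph{low} if its level is at most $r-2$. Call block $i$ \emph{marked} if $u_i$ is low and $\sigma_i\ne0$. Given $\theta\in(0,1/2)$, call $\sigma$ \emph{heavy} if at least $\theta t$ blocks are marked, and \emph{light} otherwise. Let $H_2$ be the binary entropy function.

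\begin{claim}\label{claim:light}
$\displaystyle\E_{\bu,h}\sum_{\sigma\text{ light}}\hat g_{\bu,h}(\sigma)^4\le M\Big(2^{H_2(\theta)}\lambda^{-\theta}\,\frac{1+\lambda}2\Big)^t.$
\end{claim}

\begin{claim}\label{claim:heavy}
There are $M'\ge1$ and $\lambda'\in(0,1)$, depending only on $a,\gamma,d,\theta$, such that
\[
\E_{\bu,h}\sum_{\sigma\text{ heavy}}\hat g_{\bu,h}(\sigma)^4\le M'(\lambda')^t.
\]
\end{claim}

The claims are proved in Sections~\ref{sec:light} and~\ref{sec:heavy}. Choose $\theta$ so small that the base of the exponential in Claim~\ref{claim:light} is less than one. Adding the two bounds completes the induction.
\end{proof}

\subsubsection{Proof of the Light Coefficient Bound (Claim~\ref{claim:light})}\label{sec:light}

\begin{proof}
For $I\subseteq[t]$ with $|I|\le\theta t$, let $J$ be the set of blocks outside $I$ whose views are low. Every light $\sigma$ vanishes on $J$ for some such $I$, namely its set of marked blocks. There are at most $2^{H_2(\theta)t}$ choices of $I$. Fix one. Since Fourier coefficients of $g_{\bu,h}$ have magnitude at most one, Parseval gives
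\begin{equation}\label{eq:light}
\sum_{\sigma:\,\sigma_J=0}\hat g_{\bu,h}(\sigma)^4\le\sum_{\sigma:\,\sigma_J=0}\hat g_{\bu,h}(\sigma)^2=\E_{x_{J^c}}\Big(\E_{x_J}g_{\bu,h}(x)\Big)^2.
\end{equation}
Condition on $J$, and on the parts of $\bu$, $h$, and $x$ outside $J$. The views in $J$ are then independent with distribution $\mathcal D_{r-1}$. For $\omega\in\{0,1\}^{r-2}$, define an odd function on $\VV^J$ by
\[
f^\omega(z)=\E_{\nu\in E_{\bu_{J^c}}}f(z,\ x_{J^c}+\omega\cdot h_{J^c}+\nu).
\]
These functions do not depend on $\bu_J$ or $h_J$, and $g_{\bu,h}(x)=\prod_\omega f^\omega_{\bu_J}(x_J+\omega\cdot h_J)$. Expanding the square in \eqref{eq:light} produces an average over cubes of dimension $r-1$ in which each $f^\omega_{\bu_J}$ appears twice. By Lemma~\ref{lem:gowers}(b) and the inequality of arithmetic and geometric means,
\[
\E_{\bu_J,h_J}\Big(\E_{x_J}g_{\bu,h}(x)\Big)^2
\le\E_{\bu_J}\prod_\omega\norm{f^\omega_{\bu_J}}_{U^{r-1}}^2
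\le\E_\omega\E_{\bu_J}\norm{f^\omega_{\bu_J}}_{U^{r-1}}^{2^{r-1}}
\le M\lambda^{|J|}.
\]
Each view is low independently with probability $(r-1)/r\ge1/2$, and $J$ omits at most $\theta t$ low views. Hence $\E\lambda^{|J|}\le\lambda^{-\theta t}((1+\lambda)/2)^t$. Summing over $I$ proves the claim.
\end{proof}

\subsubsection{Proof of the Heavy Coefficient Bound (Claim~\ref{claim:heavy})}\label{sec:heavy}

Consider the following \emph{round} with two provers. The referee samples $u\sim\mathcal D_r$. He then independently samples $h\in S_u^{r-2}$, points $x^0,x^1\in S_u$, and $\nu^b_\omega\in E_u$ for $b\in\{0,1\}$ and $\omega\in\{0,1\}^{r-2}$.
\begin{itemize}
\item The first prover receives $(u,h)$ and answers with a label $\sigma$ of $u$.
\item The second prover receives the vectors $q^b_\omega=x^b+\omega\cdot h+\nu^b_\omega\in\VV$ and answers with a bit $\xi$. He does not receive $u$.
\end{itemize}
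The round is \emph{consistent} if $\xi=\sigma(q^0_0+q^1_0)$, or equivalently $\xi=\sigma(x^0+x^1)$. It is \emph{marked} if $u$ is low and $\sigma\ne0$. Each view has at most $Q$ labels, so we may encode labels by a fixed answer set of size $Q$.

\begin{lemma}[Nonzero Labels Cause Inconsistency]\label{lem:round}
There is $\kappa\in(0,1]$, depending only on $a,\gamma,d$, such that every strategy satisfies $\Pr[\text{inconsistent}]\ge\kappa\Pr[\text{marked}]$.
\end{lemma}
\begin{proof}
The inequality is preserved by mixtures, so consider a deterministic strategy. Let $\sigma_{u,h}$ be the first prover's answer. For $z\in\VV$, let $\tau_h(z)$ be the second prover's answer to the question $q^0_\omega=\omega\cdot h$, $q^1_\omega=z+\omega\cdot h$, or zero if this question is never asked. Call $(u,h)$ \emph{faithful} if $\sigma_{u,h}$ agrees with $\tau_h$ on $S_u$.

If they disagree at $z$, then the round is inconsistent whenever $x^0=0$, $x^1=z$, and all $\nu^b_\omega=0$. Therefore
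\begin{equation}\label{eq:unfaithful}
\Pr[\text{inconsistent}]\ge Q^{-2-2^{r-1}}\Pr[\text{unfaithful}].
\end{equation}

Now suppose $(u,h)$ is faithful and marked, with $u$ of level $l\le r-2$. Choose $z\in S_u\subseteq\LL^{\otimes l}$ with $\tau_h(z)=1$. Give each variable $v\in\mathcal V$ the value $\tau_h(z\otimes v)$, and extend linearly to $\LL$. Since $z\otimes o$ is identified with $z$, this is an assignment. It violates at least a $\gamma$ fraction of the equations. For each violated $e$, the question $((u,e),h)$ is unfaithful. Indeed, if it were faithful, then
\[
\sum_{v\in e}\tau_h(z\otimes v)=\sigma_{(u,e),h}(z\otimes e)=0,
\]
because each $z\otimes v$ in the sum lies in $S_{(u,e)}$ and $z\otimes e$ lies in $E_{(u,e)}$.

Levels $l$ and $l+1$ are equally likely, so
\[
\Pr[((u,e),h)]=\frac{\Pr[(u,h)]}{|\mathcal E|}\Big(\frac{|S_u|}{|S_{(u,e)}|}\Big)^{r-2}\ge Q^{-d}\,\frac{\Pr[(u,h)]}{|\mathcal E|}.
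\]
The question $((u,e),h)$ determines $(u,h)$. Summing gives $\Pr[\text{unfaithful}]\ge\gamma Q^{-d}\Pr[\text{faithful and marked}]$. Thus $\Pr[\text{marked}]\le(1+Q^d/\gamma)\Pr[\text{unfaithful}]$, and \eqref{eq:unfaithful} finishes the proof.
\end{proof}

The next lemma is a concentration bound in the spirit of Rao \cite{Rao}. We derive it from ordinary parallel repetition.

\begin{lemma}[Many Marked Rounds Are Unlikely]\label{lem:threshold}
Suppose $t$ independent rounds are played in parallel. For any strategy, the probability $P$ that all are consistent and at least $\theta t$ are marked is at most $M'(\lambda')^t$. Here $M'\ge1$ and $\lambda'\in(0,1)$ depend only on $a,\gamma,d,\theta$.
\end{lemma}
\begin{proof}
Let $\mathcal G_D$ be the game of $D$ parallel rounds that is won if all are consistent and at least one is marked. Suppose a strategy wins with probability $w$. Some round is then marked with probability at least $w/D$. Lemma~\ref{lem:round} applies to that round, because the provers can sample the other rounds with shared randomness. Hence $1-w\ge\kappa w/D$, and $w\le1-\kappa/(2D)$. There are $(2Q)^D$ pairs of answers. By Theorem~\ref{thm:pr}, the $t'$-fold repetition of $\mathcal G_D$ has value at most $\exp(-\kappa't'/D^4)$, where $\kappa'>0$ depends only on $\kappa$ and $Q$.

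Put $t'=\lfloor\theta t/(2D)\rfloor$. To play the repeated game, the provers choose a shared random sequence of $Dt'$ distinct indices in $[t]$. They place their questions at these indices, sample the other rounds with shared randomness, and apply the given strategy for $t$ rounds. The outcome of the $t$ rounds is independent of the chosen sequence.

Condition on an outcome counted by $P$. Given the earlier indices, each successive index is marked with probability at least $\theta/2$. So all $t'$ groups of $D$ indices contain a marked round with probability at least $(1-\exp(-\theta D/2))^{t'}$. It follows that
\[
P\cdot\big(1-\exp(-\theta D/2)\big)^{t'}\le\exp(-\kappa't'/D^4).
\]
Choose a constant $D$ with $1-\exp(-\theta D/2)\ge\exp(-\kappa'/(2D^4))$. Then $P\le\exp(-\kappa't'/(2D^4))$, as required.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:heavy}]
We use $f$ to play $t$ rounds. The first prover knows $(\bu,h)$ and answers $\sigma$ with probability $\hat g_{\bu,h}(\sigma)^2$. The second prover knows the vectors $q^b_{i,\omega}$ from every round $i$. He forms the function
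\[
G(b_1,\dots,b_t)=\prod_{\omega\in\{0,1\}^{r-2}}f\big(q^{b_1}_{1,\omega},\dots,q^{b_t}_{t,\omega}\big)
\]
on $\F_2^t$ and answers $\xi\in\F_2^t$ with probability $\hat G(\xi)^2$. The provers sample independently. By Parseval, each list of probabilities sums to at most one, and any remaining probability is used arbitrarily.

Fix $\bu$, $h$, and $\sigma$. For $b\in\F_2^t$, write $x^b=(x_1^{b_1},\dots,x_t^{b_t})$. The consistent answer is $\xi^*_i=\sigma_i(x_i^0+x_i^1)$, and it satisfies $\sigma(x^b)=\sigma(x^{\mathbf 0})+\xi^*\cdot b$. For each fixed $b$, the point $x^b$ is uniform in $S_\bu$, and the noise vectors appearing in $G(b)$ are independent and uniform in $E_\bu$. Averaging over the points and the noise therefore gives
\[
\E\Big[(-1)^{\sigma(x^{\mathbf 0})}\hat G(\xi^*)\Big]=\E_b\E\Big[(-1)^{\sigma(x^b)}G(b)\Big]=\hat g_{\bu,h}(\sigma).
\]
By Jensen's inequality, the second prover answers $\xi^*$ with probability at least $\hat g_{\bu,h}(\sigma)^2$. This strategy thus has $P\ge\E_{\bu,h}\sum_{\sigma\text{ heavy}}\hat g_{\bu,h}(\sigma)^4$. Apply Lemma~\ref{lem:threshold}.
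\end{proof}

\subsection{From Linear Systems to Graphs}\label{sec:graph}

Our graph records conflicts between runs of the hypergraph test, in the manner of \cite{FGLSS}.

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
Apply Lemma~\ref{lem:linear} with $c=C_0d+1$, and set
\[
t=R^{C_0d},\qquad y=dR^{C_0}=d\,t^{1/d}.
\]
The arity bound $a=4^c$, the soundness $\gamma=4^{-c}$, and $Q$ depend only on $d$. Also $\binom yd\ge(y/d)^d=t$.

\emph{Construction.} A vertex is a random seed for sampling $\bu\sim\mathcal D_d^t$ and independent $h_1,\dots,h_y\in S_\bu$. For each block, the seed specifies a level $l$, a sequence of $d-1$ equations of which the first $l$ form the view $u$, and $y$ elements of $[Q]$. These elements are mapped evenly onto $S_u$, whose size divides $Q$. Thus
\[
\log|V(\Gamma)|=t\log\big(d\,|\mathcal E|^{d-1}Q^y\big)=O_d(t^{1+1/d}).
\]
For each $d$-element set $T\subseteq[y]$, a vertex determines the coset $h_T+E_\bu$, where $h_T=\sum_{j\in T}h_j$. Call it the \emph{$T$-coset} of the vertex. Two points of $\VV^t$ are \emph{opposite} if one is obtained from the other by adding $\bo$ to an odd number of blocks. Join two vertices if, for some $T$, a point in the $T$-coset of one is opposite to a point in the $T$-coset of the other.

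We show next that no loop arises when $\varphi$ is satisfiable. If a loop arises, output the complete graph on $2^t$ vertices instead. The construction takes quasi-polynomial time.

\emph{Satisfiable formulas.} Call a vertex \emph{good} for an assignment $\sigma$ if $\sigma$ violates no equation in its views. Define the linear map $\bar\sigma(z)=\sum_i\sigma^{\otimes(d-1)}(z_i)$ on $\VV^t$. It takes different values at opposite points, and it vanishes on $E_\bu$ for every good vertex.

Give a good vertex the color $(\bar\sigma(h_1),\dots,\bar\sigma(h_y))$. This color determines the constant value of $\bar\sigma$ on each of its $T$-cosets. So good vertices have no loops, and two good vertices of the same color are not adjacent.

Under the distribution from Lemma~\ref{lem:linear}(a), each vertex is good with probability at least $1-dtR^{-c}=1-d/R\ge1/2$. By a union bound, there are $\lfloor\log|V(\Gamma)|\rfloor+1$ assignments such that every vertex is good for one of them. Using separate colors for each assignment gives $\chi(\Gamma)\le2^y(\log|V(\Gamma)|+1)$. This proves (a).

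\emph{Unsatisfiable formulas.} We may assume there are no loops. Let $I$ be an independent set, and let $Z_T$ be the union of the $T$-cosets of its vertices. No two points of $Z_T$ are opposite. Hence there is an odd function $f^T$ equal to $1$ on $Z_T$: extend by oddness to all points obtained by adding $\bo$ to some blocks, and use zero elsewhere. Every vertex in $I$ has $f^T_\bu(h_T)=1$ for all $T$, so
\[
\dens(I)\le\E_{\bu,h_1,\dots,h_y}\ \prod_T\frac{1+f^T_\bu(h_T)}2 .
\]
The right side is the average, over all families $\mathcal T$ of $d$-element sets, of $\E\prod_{T\in\mathcal T}f^T_\bu(h_T)$. The empty family has weight $2^{-\binom yd}\le2^{-t}$.

For any other family, choose $T\in\mathcal T$, and fix $\bu$ and all $h_j$ with $j\notin T$. Every other member of $\mathcal T$ misses an element of $T$. Lemma~\ref{lem:gowers}(c) therefore bounds the conditional expectation by $\norm{f^T_\bu}_{U^d}$. By Jensen's inequality and Theorem~\ref{thm:lowering},
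\[
\dens(I)\le2^{-t}+\Lambda_d(t)^{1/2^d}\le2^{-\Omega_d(t)}.\qedhere
\]
\end{proof}

\section{Communicating with a Hidden Coloring}\label{sec:transfer}

We now turn an arbitrary graph into a total matrix. This section is independent of Section~\ref{sec:coloring}, and its notation is local.

\begin{theorem}[Transfer from Graphs to Total Matrices]\label{thm:transfer}
There is an absolute constant $C$ with the following property. Let $\Gamma$ be a simple graph with at most $2^\ell$ vertices, where $\ell\ge4$ is an integer, and let $2\le m\le\ell$. In time $2^{\mathrm{poly}(\ell)}$ one can construct $F:X\times X\to\{0,1\}$, vanishing on its diagonal, such that:
\begin{enumerate}[label=(\alph*)]
\item the ones of $F$ are partitioned into at most $2^{C\ell\log^2\ell}$ rectangles, which can be listed within the same time;
\item $CC(F)\le C(m\log\chi(\Gamma)+\ell)\log^2\ell$;
\item every zero set of $F$ has density at most $(C\,\iota(\Gamma)\log\ell)^{m/2}$.
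\end{enumerate}
\end{theorem}

\subsection{The Tournament Game}

Write $V=V(\Gamma)$ and set
\[
s=\lceil\log(2\ell+1)\rceil,\qquad\mathcal C=\{0,1\}^s\setminus\{0\},\qquad B=m+(2s+1)\ell.
\]
Let $b$ be the least even integer with $3^b\ge(4m)^4$, and put $\Sigma=\F_3^b$ and $q=|\Sigma|$. Fix a nondegenerate alternating bilinear form $g:\Sigma\times\Sigma\to\F_3$, so that $g(a,a)=0$ for all $a$. Note that $|\mathcal C|\ge2\ell$, and that $s$, $\log B$, and $\log q$ are all $O(\log\ell)$.

\begin{definition}[Observations]
The \emph{candidates} are the elements of $[m]$. An observation $x\in X$ consists of the following coordinates, chosen freely:
\begin{itemize}
\item a \emph{track} $w_{ij}=w_{ji}\in\Sigma^B$ for each unordered pair of distinct candidates $i,j$;
\item a \emph{key} $u_i\in V^s$ for each candidate $i$;
\item a \emph{cell} $z_{i,c}\in\mathbb Z_B^{[m]\setminus\{i\}}$ for each candidate $i$ and each $c\in\mathcal C$.
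\end{itemize}
\end{definition}

Alice holds $x$ and Bob holds $x'$; primes denote Bob's coordinates. For $i<j$, position $p\in[B]$ of their common track is \emph{won by $i$}, \emph{won by $j$}, or \emph{tied} when $g(w_{ij}(p),w'_{ij}(p))$ equals $1$, $-1$, or $0$, respectively.

A pair $u,u'\in V^s$ \emph{has address} $c\in\mathcal C$ if $u(l)=u'(l)$ whenever $c_l=0$, and $u(l)$ is adjacent to $u'(l)$ whenever $c_l=1$. A pair has at most one address.

\begin{definition}[The Tournament Game]\label{def:game}
Candidate $i$ is \emph{valid} for $(x,x')$ if:
\begin{enumerate}[label=(V\arabic*)]
\item the pair $(u_i,u'_i)$ has an address $c\in\mathcal C$;
\item the \emph{pointers} $(p_j)_{j\ne i}=z_{i,c}+z'_{i,c}$, read as integers in $[B]$, satisfy $\sum_jp_j\le B$;
\item for each $j\ne i$, position $p_j$ of the track $\{i,j\}$ is won by $i$, and all earlier positions are tied.
\end{enumerate}
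Set $F(x,x')=1$ if some candidate is valid, and $F(x,x')=0$ otherwise.
\end{definition}

An observation has $\mathrm{poly}(\ell)$ bits, so $F$ can be written down in time $2^{\mathrm{poly}(\ell)}$. Equal keys have no address, so $F(x,x)=0$. The definition does not refer to any coloring.

\subsection{A Short Policy from a Coloring}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(a) and (b)]
The agents can \emph{check} a given candidate $i$ as follows. They publish their keys, which settles (V1). If there is an address, they publish the two cells at that address, which settles (V2). If (V2) holds, they publish the first $p_j$ symbols of each track $\{i,j\}$, which settles (V3). The cost is
\[
O(s\ell+m\log B+B\log q)=O(\ell\log^2\ell).
\]
Two candidates cannot both be valid, because each would have to win the first untied position of their common track. The accepting leaves of the $m$ checks therefore partition the ones of $F$. This proves (a).

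For (b), fix a proper coloring with $\chi(\Gamma)$ colors. The policy has three stages.
\begin{enumerate}
\item \textbf{Guess the addresses.} Alice sends the colors of all $ms$ vertices in her keys. For each $i$, Bob replies with $\hat c_i\in\{0,1\}^s$, indicating where his colors differ from hers. If $i$ is valid, then $\hat c_i$ is its address. Discard every $i$ with $\hat c_i=0$.
\item \textbf{Eliminate.} While two candidates $i,j$ remain, the agents publish entry $j$ of their cells $(i,\hat c_i)$ and entry $i$ of their cells $(j,\hat c_j)$. Let $p,p'\in[B]$ be the respective sums. Exchanging the names $i$ and $j$ if necessary, assume $p\le p'$. The agents publish their symbols at position $p$ of the track $\{i,j\}$. They discard $j$ if $i$ wins this position, and discard $i$ otherwise.
\item \textbf{Check.} If a candidate remains, the agents check it. Charlie plays $1$ exactly when that check succeeds.
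\end{enumerate}
No valid candidate is discarded in the second stage. If $i$ is valid, then $p$ is its true pointer, so $i$ wins position $p$. If $j$ is valid, then $p'$ is its true pointer, so position $p\le p'$ is tied or won by $j$. Hence the policy is correct on every pair of observations.

The stages cost at most $ms(\log\chi(\Gamma)+2)$, $O(m\log\ell)$, and $O(\ell\log^2\ell)$ bits. Since $m\le\ell$, this proves (b).
\end{proof}

\subsection{Zero Sets Are Small}

The lower bound uses two lemmas. The first says that a dense set of keys realizes every address. The second says that a dense set of tracks lets a candidate win within its budget.

\begin{lemma}[Realizing an Address]\label{lem:address}
For every $c\in\mathcal C$, every subset of $V^s$ of density greater than $s\,\iota(\Gamma)$ contains a pair with address $c$.
\end{lemma}

\begin{lemma}[Winning All Races]\label{lem:race}
Fix a candidate $i$, and let $W\subseteq(\Sigma^B)^{[m]\setminus\{i\}}$ be a set of values for its tracks with $\dens(W)\ge2^{-(B-m)}$. Then there are $w,w'\in W$ and pointers $(p_j)_{j\ne i}$ with $\sum_jp_j\le B$ that satisfy (V3).
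\end{lemma}

We first deduce the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}(c)]
Let $I$ be a zero set. For each candidate $i$, let $I_i$ be the projection of $I$ onto the tracks, key, and cells of $i$. Put $\delta=16s\,\iota(\Gamma)$. We show that $\dens(I_i)<\delta$ for every $i$. Each coordinate belongs to at most two candidates, so Lemma~\ref{lem:shearer} then gives $\dens(I)\le\delta^{m/2}$, as required.

Suppose that $\dens(I_i)\ge\delta$. Since $\iota(\Gamma)\ge2^{-\ell}$, we have $\delta/8\ge2^{-\ell}$. Write the elements of $I_i$ as $(w,u,z)$, where $w$ lists the tracks, $u$ is the key, and $z=(z_c)_{c\in\mathcal C}$ lists the cells. Let $Z_{w,u}=\{z:(w,u,z)\in I_i\}$.

\emph{Choosing an address.} Call a cell $c$ \emph{free} at $(w,u)$ if the projection of $Z_{w,u}$ onto that cell has density greater than $1/2$. At least a $\delta/2$ fraction of the pairs $(w,u)$ have $\dens(Z_{w,u})\ge\delta/2\ge2^{-\ell}$. A set lies in the product of its projections, so at each such pair at most $\ell\le|\mathcal C|/2$ cells are not free. By averaging, one cell $c$ is free at a set of pairs $(w,u)$ of density at least $\delta/4$.

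\emph{Choosing the keys.} For at least a $\delta/8$ fraction of all $w$, the set of $u$ such that $c$ is free at $(w,u)$ has density at least $\delta/8>s\,\iota(\Gamma)$. By Lemma~\ref{lem:address}, this set contains a pair with address $c$. There are at most $2^{2s\ell}$ pairs of keys. So we can fix one pair $(u,u')$ with address $c$ for which
\[
W=\{w:\ c\text{ is free at both }(w,u)\text{ and }(w,u')\}
\]
has density at least $(\delta/8)2^{-2s\ell}\ge2^{-(2s+1)\ell}=2^{-(B-m)}$.

\emph{Choosing the tracks and cells.} Lemma~\ref{lem:race} gives $w,w'\in W$ and a pointer vector $p$. The projections of $Z_{w,u}$ and $Z_{w',u'}$ onto cell $c$ each contain more than half of the group $\mathbb Z_B^{[m]\setminus\{i\}}$, so their sumset is the whole group. Choose $z\in Z_{w,u}$ and $z'\in Z_{w',u'}$ with $z_c+z'_c=p$.

Extend $(w,u,z)$ and $(w',u',z')$ to $x,x'\in I$. The validity of $i$ depends only on the coordinates we have chosen, and (V1)--(V3) all hold. Thus $F(x,x')=1$, which contradicts the assumption that $I$ is a zero set.
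\end{proof}

\subsubsection{Proof of the Address Lemma (Lemma~\ref{lem:address})}

\begin{proof}
In the product $H_1\times H_2$ of two graphs, two pairs are adjacent if they are adjacent in both coordinates. We first show that
\begin{equation}\label{eq:product}
\iota(H_1\times H_2)\le\iota(H_1)+\iota(H_2),
\end{equation}
using a decomposition found in Zhu \cite{Zhu}. Let $J$ be independent in the product. Let $J_1$ consist of those $(v_1,v_2)\in J$ for which $(v_1,v_2')\in J$ for some neighbor $v_2'$ of $v_2$, and put $J_2=J\setminus J_1$.

For fixed $v_1$, the section of $J_2$ is independent in $H_2$ by definition. For fixed $v_2$, the section of $J_1$ is independent in $H_1$. Indeed, if it contained adjacent vertices $v_1$ and $v_1'$, then $J$ would contain two adjacent pairs $(v_1,v_2')$ and $(v_1',v_2)$. This proves \eqref{eq:product}.

Now take a subset of $V^s$ of density greater than $s\,\iota(\Gamma)$. By averaging, we can fix the coordinates with $c_l=0$ so that the remaining section has at least the same density. It lies in a product of between $1$ and $s$ copies of $\Gamma$. By \eqref{eq:product} it contains an edge, and that edge gives a pair with address $c$.
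\end{proof}

\subsubsection{Proof of the Race Lemma (Lemma~\ref{lem:race})}

The argument adapts the blockwise density method of \cite{GLMWZ} to prefixes.

\begin{proof}
A \emph{cylinder} $\rho$ is obtained by fixing the first $l_j\ge0$ symbols of the track $\{i,j\}$, for each $j\ne i$. Its \emph{length} is $|\rho|=\sum_jl_j$. Let $\Delta(\rho)$ be the relative density of $W$ inside $\rho$. Choose a cylinder of maximum length subject to
\[
\Delta(\rho)\ge q^{|\rho|/4}\dens(W).
\]
The cylinder of length zero qualifies, so such a choice exists. Since $\Delta(\rho)\le1$ and $q^{1/4}\ge2$, we have $|\rho|\le B-m$. Set $p_j=l_j+1$, so that $\sum_jp_j\le B$. Any two elements of $\rho$ tie at every position before $p_j$, because $g$ is alternating.

Draw $w,w'$ independently from $W\cap\rho$. Let $a_j$ and $a'_j$ be their symbols at position $p_j$ of the track $\{i,j\}$. For a nonempty set $S\subseteq[m]\setminus\{i\}$ and $\alpha\in\Sigma^S$, the condition $a_S=\alpha$ defines a longer cylinder $\rho'$. Maximality gives $\Delta(\rho')<q^{|S|/4}\Delta(\rho)$, and hence
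\[
\Pr[a_S=\alpha]=q^{-|S|}\,\frac{\Delta(\rho')}{\Delta(\rho)}\le q^{-3|S|/4}.
\]
So the probability vector of $a_S$ has squared Euclidean norm at most $q^{-3|S|/4}$.

Let $\zeta$ be a primitive cube root of unity, and let $\mu\in\F_3^{[m]\setminus\{i\}}$ have nonempty support $S$. Since $g$ is nondegenerate, the matrix with entries $\zeta^{\sum_{j\in S}\mu_jg(\alpha_j,\alpha'_j)}$, indexed by $\alpha,\alpha'\in\Sigma^S$, has orthogonal rows. Its operator norm is $q^{|S|/2}$. Therefore
\[
\Big|\E\,\zeta^{\sum_j\mu_jg(a_j,a'_j)}\Big|\le q^{|S|/2}q^{-3|S|/4}\le(4m)^{-|S|}.
\]
The sum of these bounds over all $\mu\ne0$ is $(1+\frac1{2m})^{m-1}-1<1$. By Fourier inversion, the vector $(g(a_j,a'_j))_{j\ne i}$ takes every value with positive probability. In particular, for some $w,w'$, candidate $i$ wins position $p_j$ on every track.
\end{proof}

\section{The Quadratic Price of Perfect Play}

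\subsection{The Gap Theorem}

\begin{theorem}[Nearly Quadratic Hardness]\label{thm:main}
For every $\epsilon\in(0,1)$, a deterministic quasi-polynomial time algorithm maps a 3CNF formula $\varphi$ to an integer $k\ge\log|\varphi|$, a square Boolean matrix $F$ vanishing on its diagonal, and a partition of the ones of $F$ into at most $2^k$ rectangles, such that:
\begin{enumerate}[label=(\alph*)]
\item if $\varphi$ is satisfiable, then $CC(F)\le k$;
\item if $\varphi$ is unsatisfiable, then every zero set has density at most $2^{-k^{2-\epsilon}}$, and
\[
CC(F)\ge\log N(F)\ge\log\Cov(F)\ge k^{2-\epsilon}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Take $d=\lceil4/\epsilon\rceil$, and obtain $\Gamma$ and $t$ from Theorem~\ref{thm:coloring}. Apply Theorem~\ref{thm:transfer} with
\[
m=t,\qquad\ell=\max\{t,\lceil\log|V(\Gamma)|\rceil\}=O_d(t^{1+1/d}),
\]
and set $k=\lceil t^{1+2/d}\rceil$. Since $\ell$ is polylogarithmic in $|\varphi|$, the running time is quasi-polynomial. For large $|\varphi|$, the partition has at most $2^{C\ell\log^2\ell}\le2^k$ rectangles.

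If $\varphi$ is satisfiable, then $CC(F)=O_d(t^{1+1/d}\log^2t)\le k$. Otherwise, every zero set has density at most
\[
\big(C\,2^{-\Omega_d(t)}\log\ell\big)^{t/2}=2^{-\Omega_d(t^2)}.
\]
Our choice of $d$ gives $(1+2/d)(2-\epsilon)<2$, so this density is at most $2^{-k^{2-\epsilon}}$ for large $|\varphi|$. Proposition~\ref{prop:diag} and \eqref{eq:basic} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-main}]
Composing a distinguisher with the reduction decides satisfiability in quasi-polynomial time. Suppose instead that an algorithm always outputs a perfect policy of length $O(CC(F)^{2-\epsilon})$. Use the reduction with $\epsilon/2$. For large formulas, the policy has length less than $k^{2-\epsilon/2}$ exactly when $\varphi$ is satisfiable.
\end{proof}

\subsection{Games That Require Almost Full Revelation}

We shrink the game by sampling observations. Related arguments that retain the complexity of a low-rank matrix in a small submatrix appear in \cite{GHM,Mac}. In our case the small partition of the ones allows a direct union bound.

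\begin{theorem}[Hardness at the Scale of the Observations]\label{thm:small}
For every $\epsilon\in(0,1/2)$, a randomized quasi-polynomial time algorithm maps a 3CNF formula $\varphi$ to a Boolean $n\times n$ matrix $F'$ such that:
\begin{enumerate}[label=(\alph*)]
\item if $\varphi$ is satisfiable, then $CC(F')\le(\log n)^{1/2+\epsilon}$;
\item if $\varphi$ is unsatisfiable, then $CC(F')\ge\log n-(\log n)^{1/2+\epsilon}$ with probability at least $9/10$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $F:X\times X\to\{0,1\}$ and $k$ from Theorem~\ref{thm:main}. Put $K=\lfloor k^{2-\epsilon}\rfloor$ and $n=2^{K+k}$. Sample $x_1,\dots,x_n\in X$ independently, and set $F'(i,j)=F(x_i,x_j)$. We have $\log n\ge k^{2-\epsilon}$ and $(2-\epsilon)(1/2+\epsilon)>1$. Hence $k+3\le(\log n)^{1/2+\epsilon}$ for large $|\varphi|$. Part (a) follows from $CC(F')\le CC(F)$.

For (b), consider the rectangles $A\times B$ that partition the ones of $F$. Choose one side, $A$ or $B$, of each rectangle, and delete all the chosen sides from $X$. Call the result a \emph{container}. There are at most $2^{2^k}$ containers. Each is a zero set, so it has density at most $2^{-K}$. Conversely, a zero set is disjoint from at least one side of every rectangle, so it lies in a container.

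The number of samples in a fixed container has mean at most $2^k$. By the Chernoff bound, it reaches $6\cdot2^k$ with probability at most $2^{-6\cdot2^k}$. So, except with probability $2^{-5\cdot2^k}$, every container receives fewer than $6\cdot2^k$ samples. A zero set of $F'$ corresponds to samples that lie in a zero set of $F$, and therefore has fewer than $6\cdot2^k$ elements. Proposition~\ref{prop:diag} gives $CC(F')\ge\log n-k-3$.
\end{proof}

Theorem~\ref{thm:intro-small} follows by composing a distinguisher with this reduction. For an approximation ratio $(\log n)^\beta$ with $\beta<1/2$, take $\epsilon<1/2-\beta$.

\subsection{Why the Exponent Is Two}

\begin{proposition}[The Log-Rank Barrier]\label{prop:barrier}
Suppose that, for constants $C$ and $\beta\ge1$, every nonzero Boolean matrix satisfies $CC(F)\le C(1+\log\rank F)^\beta$. Then a polynomial-time algorithm distinguishes $CC(F)\le k$ from $CC(F)>C(1+k)^\beta$. Moreover, $CC(F)$ can be approximated within $O((\log n)^{1-1/\beta})$ in polynomial time.
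\end{proposition}
\begin{proof}
For the first statement, test whether $\rank(F)\le2^k$ and use \eqref{eq:basic}. For the second, we may assume $F$ is not constant. With $L=1+\log\rank F$, we have
\[
L/2\le CC(F)\le\min\{CL^\beta,\ \log n+2\}\le(CL^\beta)^{1/\beta}(\log n+2)^{1-1/\beta}.\qedhere
\]
\end{proof}

The hypothesis fails for $\beta<2$ \cite{GPW}. No counterexample is known for $\beta=2$; the strongest separation is the exactly quadratic one of \cite{Pab}.

\begin{remark}[A Version with a Matching Upper Bound]
Suppose the input includes a partition of the ones into at most $2^k$ rectangles, as it does in Theorem~\ref{thm:main}. Yannakakis's protocol \cite{Yan} then plays perfectly with $O(k^2)$ bits, and each message can be computed in polynomial time. By Theorem~\ref{thm:main}, unless $\mathrm{NP}\subseteq\mathrm{QP}$, no efficient designer can guarantee $O(k^{2-\epsilon})$ bits, even when a $k$-bit policy is promised to exist. For this version of the problem, the exponent $2$ is tight without any assumption about rank.
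\end{remark}

\section{Additional Related Work}

\paragraph{Other hardness results for communication.}
Ilango, Loff, and Oliveira \cite{ILO} reduce coloring to the communication complexity of partial functions, and the lower bound of \cite{BEHR} builds on their reduction. For total functions, Hirahara, Ilango, and Loff \cite{HIL21} treat protocols with a bounded number of rounds. Hardness of covering one color of a matrix by rectangles follows from hardness of coloring \cite{LY}. Such reductions do not directly apply to $CC(F)$, since a small cover of one color need not give a short policy. Theorem~\ref{thm:main} has a short policy on one side of the gap and no small cover on the other.

\paragraph{Quadratic separations.}
G\"o\"os, Pitassi, and Watson \cite{GPW} used pointers to separate deterministic communication from the logarithm of the rank almost quadratically. Balodis et al.\ \cite{BBGJK} obtained a similar separation for the cover number, and Pabbaraju \cite{Pab} removed the logarithmic losses. Our races and their shared budget are adapted from the last work. The addressed cells come from \cite{ABK,ABB}. What Theorem~\ref{thm:transfer} adds is control over the separation: it is present when the input graph has no large independent set, and it disappears when the graph has a good coloring.

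\paragraph{Coloring and linearity tests.}
Strong hardness results for chromatic number were proved by Feige and Kilian \cite{FK}, Khot \cite{Kho}, Khot and Ponnuswami \cite{KP}, and Zuckerman \cite{Zuc}. Like \cite{Kho,KP}, Section~\ref{sec:coloring} starts from linear equations and queries linear forms, which keeps the graph small. Samorodnitsky and Trevisan \cite{ST} connected hypergraph tests to Gowers norms. Summing answers over independent blocks to reduce bias is central to Chan's work \cite{Chan}. We use the tensor views of Section~\ref{sec:lowering} to reduce each step of degree lowering to a two-prover game.

\section{Discussion}

Independent observations and a unique correct action do not make near-optimal communication easy to plan. Under standard assumptions, an efficient algorithm cannot tell a game that needs about $\sqrt{\log n}$ bits from one that needs almost all $\log n$. Two questions follow from the proof.

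\paragraph{A matching algorithm.}
Can a perfect policy of length $CC(F)^{2+o(1)}$ be found in polynomial time from the matrix alone? A quadratic log-rank bound would allow the optimal length to be estimated this accurately, but would not by itself produce the policy. An algorithm might also exist without such a bound.

\paragraph{Near-perfect play.}
Our lower bound concerns the diagonal of the matrix, which has very small probability under independent observations. It therefore says nothing about policies that may lose a constant amount of utility. It would be interesting to determine the exact price of efficiency for independent observations in that regime.

\end{document}
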